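\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsfonts,amsthm}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\CS{\mathcal{S}}
\def\N{\mathcal{N}}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\begin{document}

\title{Unboundedness of multiplier and wave thresholds\\
for sub-Laplacians in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many derivatives are needed in $L^p$ estimates for spectral
multipliers and for the wave equation of a sub-Laplacian. Using waves
whose cross section expands adiabatically, we show that for every
$p\neq2$ this number is unbounded among sub-Laplacians on
four-dimensional manifolds. Thus no Mihlin--H\"ormander, Miyachi--Peral or
Bochner--Riesz theorem for general sub-Laplacians can be stated in terms of
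the topological dimension. The wave estimate with the Euclidean exponent
already fails in dimension three.
\end{abstract}

\section{Introduction}

For the Laplacian on $\R^d$, the Mihlin--H\"ormander theorem on $L^p$
requires $d|1/p-1/2|$ derivatives of the multiplier, and the wave
propagator loses $(d-1)|1/p-1/2|$ derivatives \cite{Mi,Pe}. The same
thresholds hold on compact Riemannian manifolds \cite{SS,SSS}.

For a sub-Laplacian, the general multiplier theorems use the homogeneous
dimension $Q$ in place of $d$ \cite{Ch,MaMe,DOS}. Hebisch \cite{He} and
M\"uller and Stein \cite{MS94} discovered that on Heisenberg groups the
topological dimension $d<Q$ suffices. The wave equation on these groups
also has the Euclidean exponent \cite{MS99,MSe}. Multiplier theorems of
order $d/2$ have since been proved for many Grushin operators
\cite{MaSi,MM14,CS}. For the operators in the plane treated in \cite{DM},
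this order suffices however large $Q$ is. On groups of step two the
threshold lies in $[d/2,Q/2)$ \cite{MM16}.

The closest earlier result is due to Martini, M\"uller and Nicolussi Golo
\cite{MMN}. They proved that the two Euclidean exponents are lower bounds
for \emph{every} sub-Laplacian. This leaves the question whether the
topological dimension always gives the thresholds, or at least bounds them.

We prove that it does not bound them. For the operator
\begin{align*}
-\partial_r^2-\partial_w^2-w^{2k}\partial_x^2-r^{2k+4}x^2\partial_y^2
\quad\text{on }\R^4,
\end{align*}
both estimates require at least $\frac{k+6}{4}|1/p-1/2|$ derivatives.
For $-\partial_r^2-r^2\partial_x^2-x^2\partial_y^2$ on $\R^3$, the wave
estimate requires at least $\frac{13}{6}|1/p-1/2|$, whereas the Euclidean
coefficient is $2$. Both statements are local and give examples on compact
manifolds.

The mechanism is the following. A large frequency in $y$ traps a wave near
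the $r$-axis. The wave moves along the axis and stays in the ground state
of the trap. In the four-dimensional example the trap weakens as $r\to0$,
so the ground state expands by the dilations of the Grushin plane $(w,x)$.
This costs nothing in $L^2$. But the volume occupied by the wave grows with
the \emph{homogeneous} dimension $k+2$ of that plane, and $L^p$ norms
detect this.

We use two classical tools. One is the first corrector of adiabatic
perturbation theory \cite{Ka,Te}. The other is Simon's observation
\cite{Si} that potentials such as $w^2\xi^2$ have discrete spectrum.

Section 2 defines the estimates and the models, and introduces a class of
oscillatory integrals. Section 3 constructs the waves and proves the basic
lower bound. Section 4 deduces the results on thresholds. Two auxiliary
lemmas are proved in the appendices.

\section{Preliminaries}

\subsection{Sub-Laplacians}

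Let $M$ be a manifold with a smooth positive measure, and let
$X_1,\dots,X_m$ be smooth real vector fields satisfying H\"ormander's
bracket condition. The sub-Laplacian $L$ is the Friedrichs extension of
$\sum X_i^*X_i$ on $C_c^\infty(M)$. The operators $e^{-tL}$ are contractions
on every $L^p$. Since $L$ commutes with complex conjugation, a bounded
function of $L$ has the same norm on $L^p$ and on $L^{p'}$.

Fix a non-zero $\omega\in C_c^\infty(0,\infty)$ and put
$\|F\|_{(\nu)}=\sup_{R>0}\|\omega F(R\,\cdot)\|_{C^\nu}$.

\begin{defi}
Let $1\leq p\leq\infty$ and $\nu\geq0$. We say that $L$ satisfies, on $L^p$
and with order $\nu$,
\begin{itemize}
\item the multiplier estimate if
$\|F(\sqrt L)\|_{p\to p}\leq C\|F\|_{(\nu)}$ for all
$F\in C_c^\infty(0,\infty)$;
\item the wave estimate if, for some $\varepsilon>0$,
\[
\sup_{0<t\leq\varepsilon}
\|(1+t^2L)^{-\nu/2}\cos(t\sqrt L)\|_{p\to p}<\infty;
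\]
\item the Bochner--Riesz estimate if
$\sup_{R>0}\|(1-L/R)_+^\nu\|_{p\to p}<\infty$.
\end{itemize}
\end{defi}

\subsection{Two models}

Let $k,l\geq1$ be integers. We consider
\begin{align*}
L_{\rm I}&=-\partial_r^2-r^{2l}\partial_x^2-x^2\partial_y^2
&&\text{on }\R^3,\\
L_{\rm II}&=-\partial_r^2-\partial_w^2-w^{2k}\partial_x^2
-r^{2l}x^2\partial_y^2&&\text{on }\R^4.
\end{align*}
Each is minus a sum of squares of divergence-free polynomial vector fields
which satisfy the bracket condition.

\begin{defi}
A sub-Laplacian $L$ contains one of these models if, in some chart centered
at a point of $M$, the measure is Lebesgue measure and $L$ is given by the
model.
\end{defi}

We write the coordinates as $(r,v,y)$ and treat the two models together,
with the following notation.
\[
\begin{array}{c|c|c|c|c|c|c}
 &v&H&\delta_av&q&j&\iota\\ \hline
{\rm I}&x&-\partial_x^2+x^2&ax&1&l&-1\\
{\rm II}&(w,x)&-\partial_w^2-w^{2k}\partial_x^2+x^2&(aw,a^{k+1}x)&k+2&2l/q&1
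\end{array}
\]
Put $b=1$ in model I and $b=2/q$ in model II, so that $0<b\leq1$. For $a>0$
let $U_a\phi=a^{q/2}\phi\circ\delta_a$. Then
\begin{align}
\|U_a\phi\|_n=a^{q(1/2-1/n)}\|\phi\|_n,\qquad a\,\partial_aU_a=U_aD,
\label{eq:U}
\end{align}
where $D$ is a real skew-symmetric first order operator which preserves
the Schwartz space $\CS$. For $r,\eta>0$, direct substitution shows that
both models satisfy
\begin{align}
e^{-i\eta y}Le^{i\eta y}=-\partial_r^2+\eta^br^j\,U_aHU_a^{-1},
\qquad a=\eta^{b/2}r^{\iota j/2},
\label{eq:red}
\end{align}
on functions of $(r,v)$.

\begin{lem}\label{lem:ground}
There are $E>0$ and $\phi,\phi_1\in\CS$ such that $\|\phi\|_2=1$,
$H\phi=E\phi$ and $(H-E)\phi_1=D\phi$.
\end{lem}

The proof is in Appendix B.

\subsection{The phase}

From now on $L$ contains one of the models. Fix $0<\ell<1/3$ so small that
the chart contains the segment $0\leq r\leq3\ell$ of the $r$-axis. Let
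$\tau$ be a large parameter. Constants may depend on the model and on
$\ell$, but never on $\tau$. Put
\[
s=\tau^{-1/(j+2)},\qquad
(r_0,r_1,h)=
\begin{cases}
(3s,\ \ell,\ \ell/2)&\text{in model I},\\
(\ell,\ 3s,\ s)&\text{in model II},
\end{cases}
\qquad \varrho=\frac{h}{\log\tau}.
\]
The wave will travel from $r_0$ to $r_1$. Note that $\varrho\to0$, and that
$\tau s^2$, $\tau s\varrho$ and $\tau\varrho^2$ all exceed a fixed positive
power of $\tau$.

Define $\beta_0>0$ by $E\beta_0^b(3\ell)^j=1/2$. Let $\Theta$ be the closed
disc of radius $\varrho$ about $\theta_0=(1,\beta_0)$. For
$\theta=(\alpha,\beta)\in\Theta$ and $r\in[s,3\ell]$, put
\[
\kappa=\sqrt{\alpha^2-E\beta^br^j},\qquad
\sigma(r,\theta)=\int_{r_0}^r\kappa\,dr',\qquad
T=\partial_\alpha\sigma(r_1,\theta_0).
\]
For large $\tau$ we have $1/2\leq\kappa\leq2$ and
$\ell/2\leq|T|\leq2\ell$. The number $T$ is negative in model II.

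\begin{lem}\label{lem:phase}
The phase has the following properties.
\begin{itemize}
\item[(a)] $\partial_r\partial_\alpha\sigma\geq1$, and
$|\partial_\theta^\gamma\sigma|\leq C_\gamma|r-r_0|$ for all $\gamma$.
\item[(b)] If $|r-r_1|\leq h$, then
$|\det\partial_\theta^2\sigma|\geq C^{-1}$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from $\partial_\alpha\kappa=\alpha/\kappa\geq1$ and the
boundedness of the $\theta$-derivatives of $\kappa$. For (b), put
$W=E\beta^br^j$ and $J_n=\int_{r_0}^rW\kappa^{-n}dr'$. Using
$W=\alpha^2-\kappa^2$, we find
\[
\sigma_{\alpha\alpha}=-J_3,\qquad
\sigma_{\alpha\beta}=\frac{b\alpha}{2\beta}J_3,\qquad
\sigma_{\beta\beta}=\frac{b(2-b)}{4\beta^2}J_1
-\frac{b^2\alpha^2}{4\beta^2}J_3 .
\]
The determinant is therefore $-b(2-b)J_1J_3/(4\beta^2)$. The interval of
integration contains $[\ell/3,\ell/2]$, so $J_1J_3$ is bounded below.
\end{proof}

\subsection{Oscillatory integrals}

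We use the frequency $\eta=\tau^{2/b}\beta$ and the variable
$Y=\tau^{2/b-1}y$. Then $\eta y=\tau\beta Y$, and the dilation parameter in
(\ref{eq:red}) is
\[
a=\beta^{b/2}a_r,\qquad a_r=\tau r^{\iota j/2}.
\]
In both models,
\begin{align}
a_r\gtrsim\tau^{1/2}\quad(s\leq r\leq3\ell),\qquad
a_{r_0}/a_{r_1}\asymp s^{-j/2}.
\label{eq:a}
\end{align}
We multiply the measure on $M$ by the constant $\tau^{2/b-1}$, so that it
becomes $dr\,dv\,dY$ in the chart. This does not change operator norms on
$L^p$.

\begin{defi}
A family $B(r,\theta)\in\CS$, smooth in $\theta$ and depending on $\tau$,
is admissible if for each $\gamma$ the functions
$\varrho^{|\gamma|}\partial_\theta^\gamma B$ stay in a bounded subset of
$\CS$ for $r\in[s,3\ell]$, $\theta\in\Theta$ and large $\tau$.
\end{defi}

Fix a non-zero function $\chi\geq0$ in $C_c^\infty$ of the unit disc, and
put $\chi_\varrho(\theta)=\chi((\theta-\theta_0)/\varrho)$. For admissible
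$B$ define
\[
I[B](t,r,v,Y)=\int e^{i\tau\varphi}\,(U_aB)(v)\,\chi_\varrho(\theta)\,d\theta,
\qquad \varphi=\sigma(r,\theta)-\alpha t+\beta Y .
\]

\begin{lem}\label{lem:osc}
Let $B$ be admissible, $r\in[s,3\ell]$ and $|t|\leq2\ell$.
\begin{itemize}
\item[(a)] For $n=1,2$ and every $N$,
\[
\|I[B](0,r,\cdot,Y)\|_{L^n_v}\lesssim
\varrho^2a_r^{q(1/2-1/n)}
\bigl(1+\tau\varrho|r-r_0|+\tau\varrho|Y|\bigr)^{-N}.
\]
\item[(b)] Fix $c_0>0$. Then $I[B]=O(\tau^{-\infty})$ uniformly on each of
the following sets: where $|\partial_\alpha\sigma(r,\theta)-t|\geq s/2$ for
all $\theta\in\Theta$; where $|v|\geq c_0$; and where $|y|\geq c_0$.
\item[(c)] $|I[B](T,r,v,Y)|\lesssim\tau^{-1}a_{r_1}^{q/2}$.
\end{itemize}
\end{lem}

The proof is in Appendix A.

\section{Waves with an expanding cross section}

We first construct approximate eigenfunctions of $L$. Their superposition
is an approximate solution of the wave equation. It is concentrated at
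time $0$ and spread out at time $T$, and a comparison of the two gives the
lower bound.

\subsection{Approximate eigenfunctions}

With $\phi,\phi_1$ as in Lemma \ref{lem:ground}, put
\[
c=\frac{i\,\iota j\,\kappa}{\tau\beta^br^{j+1}},\qquad
B_0=\kappa^{-1/2}(\phi+c\,\phi_1).
\]
Since $\tau^{-1}=s^{j+2}$, for $s\leq r\leq3\ell$ we have
\begin{align}
|\partial_r^n\kappa|\lesssim r^{-n},\qquad
|\partial_r^nc|\lesssim\tau^{-1}r^{-j-1-n}\leq s\,r^{-n}.
\label{eq:c}
\end{align}
The same bounds hold for the $\theta$-derivatives. In particular $B_0$ is
admissible.

\begin{lem}\label{lem:quasi}
In the chart we have
\[
(L-\tau^2\alpha^2)\bigl(e^{i\eta y+i\tau\sigma}U_aB_0\bigr)
=e^{i\eta y+i\tau\sigma}R_\theta(r,v),
\]
where the remainder, defined for all $v$, satisfies
\[
\int_s^{3\ell}\|R_\theta(r,\cdot)\|_2^2\,dr\lesssim\tau^2s .
\]
\end{lem}

\begin{proof}
A prime denotes $\partial_r$. By (\ref{eq:red}), the operator acting on
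$e^{i\tau\sigma}U_aB_0$ is
\[
-\partial_r^2-\tau^2\kappa^2+\tau^2\beta^br^jU_a(H-E)U_a^{-1}.
\]
For any function $G$,
\[
(-\partial_r^2-\tau^2\kappa^2)(e^{i\tau\sigma}G)
=e^{i\tau\sigma}\bigl(-G''-2i\tau\kappa^{1/2}(\kappa^{1/2}G)'\bigr).
\]
Hence, by Lemma \ref{lem:ground},
\begin{align*}
R_\theta={}&-(U_aB_0)''-2i\tau\kappa^{1/2}(c\,U_a\phi_1)'\\
&-2i\tau\kappa^{1/2}(U_a\phi)'+\tau^2\beta^br^j\kappa^{-1/2}c\,U_aD\phi .
\end{align*}
By (\ref{eq:U}) we have $U_a'=\frac{\iota j}{2r}U_aD$, so the two terms in
the second line cancel. The operator $U_a$ is unitary and $D$ preserves
$\CS$. Therefore (\ref{eq:c}) bounds the $L^2_v$ norms of the terms in the
first line by $Cr^{-2}$ and $Cr^{-j-2}$. The integral is thus at most
$Cs^{-2j-3}=C\tau^2s$.
\end{proof}

\subsection{An approximate solution}

Choose $\psi_0(r)$ supported in $[s,3\ell]$ and equal to $1$ on
$[2s,2\ell]$, with derivatives $\psi_0^{(n)}=O(s^{-n})$. Choose
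$\psi_1(v,y)$ independent of $\tau$, equal to $1$ near the origin, and with
support so small that $\psi=\psi_0\psi_1$ is supported in the chart. Both
cutoffs take values in $[0,1]$. Put
\[
u=\psi\,I[B_0],\qquad f=u(0),\qquad g=i\tau^{-1}\partial_tu(T),\qquad
\N=\varrho/\tau .
\]
For each $t$, the function $u(t)$ belongs to $C_c^\infty(M)$.

\begin{lem}\label{lem:norms}
We have
\[
\|f\|_2\asymp\N,\qquad \|f\|_1\lesssim\tau^{-2}a_{r_0}^{-q/2},\qquad
\|g\|_\infty\lesssim\tau^{-1}a_{r_1}^{q/2}.
\]
\end{lem}

\begin{proof}
Since $g=\psi\,I[\alpha B_0](T)$, the last bound is Lemma \ref{lem:osc}(c).
The upper bounds for $f$ follow by integrating Lemma \ref{lem:osc}(a) in
$(r,Y)$. Indeed, $a_r\asymp a_{r_0}$ for $|r-r_0|\leq s$, and the remaining
values of $r$ contribute $O(\tau^{-\infty})$.

For the lower bound, consider the set
$|r-r_0|+|Y|\leq c_0/(\tau\varrho)$, with $c_0$ small and fixed. On this set
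$\psi_0=1$ and $y\to0$. Moreover, at $t=0$, Lemma \ref{lem:phase}(a) gives
$\tau|\varphi(\theta)-\varphi(\theta_0)|\leq1/2$ on $\Theta$. Because
$\varrho\to0$, $c\to0$ and $a\to\infty$, we have, uniformly on $\Theta$,
\[
\psi_1U_aB_0=\bigl(\kappa^{-1/2}U_a\phi\bigr)\big|_{\theta=\theta_0}+o(1)
\quad\text{in }L^2_v .
\]
Thus $\|f(r,\cdot,Y)\|_2\gtrsim\varrho^2$ on a set of $(r,Y)$ of measure
comparable to $(\tau\varrho)^{-2}$. This gives $\|f\|_2\gtrsim\N$.
\end{proof}

\begin{lem}\label{lem:error}
The error $\mathcal E=(\partial_t^2+L)u$ satisfies
\[
\Bigl|\int_0^T\|\mathcal E(t)\|_2\,dt\Bigr|=o(\tau\N),\qquad
\|\mathcal E(0)\|_2=o(\tau^2\N).
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:quasi},
\[
\mathcal E=\psi\,\mathcal E_1+[L,\psi]\,I[B_0],\qquad
\mathcal E_1=\int e^{i\tau\varphi}R_\theta\,\chi_\varrho\,d\theta .
\]
Below, $r$ is restricted to $[s,3\ell]$. Plancherel's theorem in $(t,Y)$
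gives
\[
\int_\R\|\mathcal E_1(t)\|_2^2\,dt
=\Bigl(\frac{2\pi}{\tau}\Bigr)^2\int\chi_\varrho^2\,\|R_\theta\|_2^2\,d\theta
\lesssim\tau^2s\,\N^2 .
\]
Plancherel's theorem in $Y$ and the Cauchy--Schwarz inequality in $\alpha$
give
\[
\|\mathcal E_1(0)\|_2^2\lesssim
\frac{\varrho}{\tau}\int\chi_\varrho^2\,\|R_\theta\|_2^2\,d\theta
\lesssim\tau^3\varrho s\,\N^2 .
\]
Since $s\to0$ and $T$ is bounded, $\psi\,\mathcal E_1$ obeys both bounds.

It remains to show that the commutator term is $O(\tau^{-\infty})$ for $t$
between $0$ and $T$. It is a finite sum of terms $I[B]$, with $B$
admissible, multiplied by functions of size $O(\tau^C)$ supported where
$\nabla\psi\neq0$. On the support of $\nabla\psi_1$ we apply the second or
third case of Lemma \ref{lem:osc}(b).

The support of $\psi_0'$ has two parts. One lies beyond $r_0$, at distance
at least $s$ from it. The other lies beyond $r_1$, at distance at least
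$h\geq s$. Now $\partial_\alpha\sigma$ increases in $r$ with slope at least
$1$. It equals $0$ at $r_0$ and $T+O(\varrho)$ at $r_1$, and
$\varrho=o(h)$. Hence $|\partial_\alpha\sigma-t|\geq s/2$ on both parts,
and the first case of Lemma \ref{lem:osc}(b) applies.
\end{proof}

\begin{prop}\label{prop:prop}
As $\tau\to\infty$,
\[
\|(\tau^{-1}\sqrt L-1)f\|_2=o(\N),\qquad
\|e^{-iT\sqrt L}f-g\|_2=o(\N).
\]
\end{prop}

\begin{proof}
The amplitudes $\varrho^{-1}(\alpha-1)B_0$ and
$\varrho^{-1}(\alpha^2-1)B_0$ are admissible. So Lemma \ref{lem:osc}(a)
gives
\[
\|i\tau^{-1}\partial_tu(0)-f\|_2+\|\tau^{-2}\partial_t^2u(0)+f\|_2
\lesssim\varrho\,\N .
\]
Since $Lf=\mathcal E(0)-\partial_t^2u(0)$, Lemma \ref{lem:error} yields
$\|(\tau^{-2}L-1)f\|_2=o(\N)$. The first assertion follows from
$|\lambda-1|\leq|\lambda^2-1|$ for $\lambda\geq0$. Duhamel's formula now
gives, in $L^2$,
\begin{align*}
\partial_tu(T)&=-\sin(T\sqrt L)\sqrt Lf+\cos(T\sqrt L)\,\partial_tu(0)
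+\int_0^T\cos\bigl((T-t)\sqrt L\bigr)\mathcal E(t)\,dt\\
&=-i\tau\,e^{-iT\sqrt L}f+o(\tau\N).\qedhere
\end{align*}
\end{proof}

\subsection{The lower bound}

Define
\[
\Gamma=2+\frac{l}{2(l+2)}\quad\text{in model I},\qquad
\Gamma=2+\frac{(l-4)(k+2)}{2(l+k+2)}\quad\text{in model II}.
\]

\begin{thm}\label{thm:lower}
Let $m_\tau$ be uniformly bounded Borel functions on $[0,\infty)$. Suppose
that $m_\tau(\lambda)-e^{-iT\lambda}\to0$ uniformly as $\tau\to\infty$ and
$\lambda/\tau\to1$. Then, for $1\leq p\leq\infty$ and large $\tau$,
\[
\|m_\tau(\sqrt L)\|_{p\to p}\gtrsim\tau^{\Gamma|1/p-1/2|}(\log\tau)^{-2}.
\]
\end{thm}

\begin{proof}
By duality we may assume $p\leq2$. Put $\mu=1/p-1/2$. By Proposition
\ref{prop:prop} and Chebyshev's inequality, there are
$\varepsilon_\tau\to0$ such that the spectral projection of $f$ to
$|\tau^{-1}\sqrt L-1|>\varepsilon_\tau$ has norm $o(\N)$. Consequently
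\[
m_\tau(\sqrt L)f=e^{-iT\sqrt L}f+o(\N)=g+o(\N)\quad\text{in }L^2 .
\]
Also $\|g\|_2=\|f\|_2+o(\N)\asymp\N$. Pairing with $g$ and using H\"older's
inequality, we obtain
\begin{align*}
\N^2&\lesssim\|m_\tau(\sqrt L)\|_{p\to p}\,\|f\|_p\|g\|_{p'}\\
&\lesssim\|m_\tau(\sqrt L)\|_{p\to p}\,
\bigl(\|f\|_1\|g\|_\infty\bigr)^{2\mu}\N^{2-4\mu}.
\end{align*}
Lemma \ref{lem:norms} and (\ref{eq:a}) now give
\[
\|m_\tau(\sqrt L)\|_{p\to p}\gtrsim
\bigl(\tau^2\varrho^4(a_{r_0}/a_{r_1})^q\bigr)^\mu
\asymp\bigl(\tau^2h^4s^{-jq/2}\bigr)^\mu(\log\tau)^{-4\mu}.
\]
In both models $jq/2$ and $h$ are explicit. In model I we have $jq/2=l/2$
and $h\asymp1$. In model II we have $jq/2=l$ and $h=s$. Substituting
$s=\tau^{-1/(j+2)}$ gives $\tau^2h^4s^{-jq/2}\asymp\tau^\Gamma$ in each
case. Finally, $4\mu\leq2$.
\end{proof}

\section{Thresholds and the topological dimension}

\subsection{Necessary conditions}

\begin{thm}\label{thm:main}
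Let $L$ contain model I or model II, and let $1\leq p\leq\infty$. If $L$
satisfies the multiplier estimate or the wave estimate on $L^p$ with order
$\nu$, then
\[
\nu\geq\Gamma\,\Bigl|\frac1p-\frac12\Bigr| .
\]
If it satisfies the Bochner--Riesz estimate with an integer order $\nu$,
then $\nu+1\geq\Gamma|1/p-1/2|$.
\end{thm}

\begin{proof}
Choose $\zeta\in C_c^\infty(0,\infty)$ with $\zeta(1)=1$, and put
$m_\tau(\lambda)=\zeta(\lambda/\tau)e^{-iT\lambda}$. Then
$\|m_\tau\|_{(\nu)}\lesssim\tau^\nu$. So Theorem \ref{thm:lower} gives the
assertion on multipliers.

For Bochner--Riesz means put $G(R)=m_\tau(\sqrt R)$. Then
\[
G(L)=\frac{(-1)^{\nu+1}}{\nu!}\int_0^\infty
R^\nu G^{(\nu+1)}(R)\,(1-L/R)_+^\nu\,dR .
\]
On the support of $G$ we have $R\asymp\tau^2$ and
$|G^{(\nu+1)}|\lesssim\tau^{-\nu-1}$. The Bochner--Riesz estimate therefore
implies $\|m_\tau(\sqrt L)\|_{p\to p}\lesssim\tau^{\nu+1}$, and Theorem
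\ref{thm:lower} applies again.

Suppose finally that the wave estimate holds for $0<t\leq\varepsilon$.
Choose $\ell<\varepsilon/3$ and an integer $N>\nu/2$. Put
$W_t(\lambda)=(1+t^2\lambda^2)^{-\nu/2}\cos t\lambda$, which is even in $t$,
and $T'=T+\pi/(2\tau)$. This time take
\[
m_\tau(\lambda)=|T\tau|^\nu\bigl(W_T(\lambda)+iW_{T'}(\lambda)\bigr)
\Bigl(\frac{1-e^{-\lambda^2/\tau^2}}{1-e^{-1}}\Bigr)^N .
\]
These functions are uniformly bounded, since
$|m_\tau(\lambda)|\lesssim(\tau/\lambda)^\nu\min(1,\lambda/\tau)^{2N}$. As
$\lambda/\tau\to1$ we have $\cos T'\lambda=-\sin T\lambda+o(1)$, so the
hypothesis of Theorem \ref{thm:lower} holds. On the other hand, the wave
estimate and the contractivity of $e^{-L/\tau^2}$ give
$\|m_\tau(\sqrt L)\|_{p\to p}\lesssim\tau^\nu$. This completes the proof.
\end{proof}

\begin{cor}\label{cor:unbounded}
Let $d\geq4$, $p\neq2$, and let $\nu\geq0$ be an integer. There is a
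sub-Laplacian on the torus $\T^d$ for which the multiplier, wave and
Bochner--Riesz estimates on $L^p$ all fail with order $\nu$.
\end{cor}

\begin{proof}
Take model II with $l=k+2$, so that $\Gamma=(k+6)/4$. Choose $k$ with
$\Gamma|1/p-1/2|>\nu+1$. Let $X_i$ be the vector fields of the model, in a
coordinate ball of $\T^4$. Let $\zeta$ be a smooth function supported in
this ball and equal to $1$ near its center. The fields $\zeta X_i$, together
with $1-\zeta$ times the four coordinate fields, satisfy the bracket
condition everywhere. Their sub-Laplacian $L$ contains the model, so
Theorem \ref{thm:main} applies.

For $d>4$ take $L-\Delta$ on $\T^4\times\T^{d-4}$. Restricting to functions
of the first factor shows that each estimate for this operator implies the
same estimate for $L$.
\end{proof}

\begin{cor}
A sub-Laplacian on a three-dimensional manifold which contains model I
loses strictly more than $2|1/p-1/2|$ derivatives in the wave estimate, for
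every $p\neq2$.
\end{cor}

\begin{proof}
In model I we have $\Gamma>2$ for every $l\geq1$.
\end{proof}

\subsection{Example}

Consider
\[
L=-\partial_r^2-\partial_w^2-w^{2k}\partial_x^2-r^{2k+4}x^2\partial_y^2
\quad\text{on }\R^4 .
\]
It is homogeneous for the weights $(1,1,k+1,2k+4)$, so its homogeneous
dimension is $Q=3k+7$.

Suppose that $F(\sqrt L)$ is of weak type $(1,1)$, with norm at most
$C\|F\|_{(\nu)}$. Interpolation with $L^2$ gives the multiplier estimate
with the same order for all $1<p<2$. Letting $p\to1$ in Theorem
\ref{thm:main}, we obtain
\[
\nu\geq\frac{k+6}{8}=\frac{Q+11}{24}.
\]
This exceeds half the topological dimension as soon as $k\geq11$, and it
grows linearly with $Q$.

We do not determine the exact thresholds of these operators. The argument
also leaves open whether the multiplier threshold can exceed the Euclidean
one in dimension three, and it makes no assertion about left-invariant
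sub-Laplacians on groups.

\setcounter{section}{0}
\renewcommand{\thesection}{\Alph{section}}
\section*{Appendices}

\section{Estimates for the oscillatory integrals}

We prove Lemma \ref{lem:osc}. Since
$\partial_\beta U_a=\frac{b}{2\beta}U_aD$, admissibility and (\ref{eq:U})
give
\begin{align}
\bigl\|\varrho^{|\gamma|}\partial_\theta^\gamma(\chi_\varrho U_aB)\bigr\|_{L^n_v}
\leq C_\gamma\,a_r^{q(1/2-1/n)},\qquad1\leq n\leq\infty .
\label{eq:amp}
\end{align}

\medskip\noindent\emph{Proof of (a).}
Put $\Delta=|r-r_0|+|Y|$. At $t=0$, Lemma \ref{lem:phase}(a) gives
\[
|\partial_\alpha\varphi|\geq|r-r_0|,\qquad
|\partial_\beta\varphi|\geq|Y|-C|r-r_0|.
\]
Hence $|\nabla_\theta\varphi|\gtrsim\Delta$, while all $\theta$-derivatives
of $\varphi$ are $O(\Delta)$. By (\ref{eq:amp}), each integration by parts
along $\nabla_\theta\varphi$ gains a factor $C(\tau\varrho\Delta)^{-1}$. The
domain of integration has area $O(\varrho^2)$. This proves (a).

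\medskip\noindent\emph{Proof of (b).}
In the first case we integrate by parts in $\alpha$. The higher derivatives
of $\varphi$ are bounded, so each step gains
$C(\tau s)^{-1}(\varrho^{-1}+s^{-1})$. This is at most a fixed negative
power of $\tau$.

In the second case $|\delta_av|\geq a|v|\gtrsim\tau^{1/2}$ by (\ref{eq:a}),
and $B$ is bounded in $\CS$.

In the third case $|Y|\geq c_0\tau$, because $b\leq1$. Thus
$|\partial_\beta\varphi|\geq|Y|/2$, and we integrate by parts in $\beta$.

\medskip\noindent\emph{Proof of (c).}
If $|r-r_1|\geq h$, then
$|\partial_\alpha\sigma-T|\geq h-C\varrho\geq s/2$, and (b) applies.

Let $|r-r_1|\leq h$, so that $a_r\asymp a_{r_1}$. Substitute
$\theta=\theta_0+\varrho z$ and put $\Lambda=\tau\varrho^2$. By
(\ref{eq:amp}), the integral equals $\varrho^2a_{r_1}^{q/2}K$, where
\[
K=\int e^{i\Lambda\Phi(z)}A(z)\,dz,\qquad
\Phi(z)=\varrho^{-2}\varphi(\theta_0+\varrho z),
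\]
and $A$ is bounded in $C_c^\infty$ of the unit disc. The derivatives of
$\Phi$ of order at least two are bounded. Its Hessian is
$\partial_\theta^2\sigma(r,\theta_0)+O(\varrho)$. By Lemma
\ref{lem:phase}(b), therefore,
\[
|\nabla\Phi(z+z')-\nabla\Phi(z)|\gtrsim|z'|
\]
whenever $z$ and $z+z'$ lie in the disc. All $z$-derivatives of
$\Phi(z+z')-\Phi(z)$ are $O(|z'|)$. Writing $|K|^2$ as a double integral and
integrating by parts three times in $z$, we get
\[
|K|^2\lesssim\int_{\R^2}(1+\Lambda|z'|)^{-3}\,dz'\lesssim\Lambda^{-2}.
\]
Since $\varrho^2\Lambda^{-1}=\tau^{-1}$, this proves (c).\hfill$\Box$

\section{The transverse ground state}

We prove Lemma \ref{lem:ground}. In model I take $E=1$ and the normalized
Gaussian $\phi$. Then $D\phi$ is a multiple of the Hermite function with
eigenvalue $5$, and $\phi_1=D\phi/4$.

In model II, the Fourier transform in $x$ preserves $\CS$ and turns $H$
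into
\[
\widetilde H=-\partial_w^2-\partial_\xi^2+w^{2k}\xi^2 .
\]
It turns $D$ into another real skew-symmetric first order operator. We
follow Simon \cite{Si}. By scaling in one variable, there is $e_k>0$ such
that
\[
-\partial_\xi^2+w^{2k}\xi^2\geq|w|^k,\qquad
-\partial_w^2+\xi^2w^{2k}\geq e_k|\xi|^{2/(k+1)} .
\]
Hence, in the sense of quadratic forms,
\begin{align}
\widetilde H\geq-\tfrac12\Delta+P,\qquad
P=\tfrac12\bigl(|w|^k+e_k|\xi|^{2/(k+1)}\bigr).
\label{eq:form}
\end{align}
Since $P\to\infty$ at infinity, $\widetilde H$ has compact resolvent and its
lowest eigenvalue $E$ is positive. For a Schr\"odinger operator with a
non-negative continuous potential, a lowest eigenvalue is simple and has a
positive eigenfunction \cite[Section XIII.12]{RS}. Let $\phi$ be this
eigenfunction, normalized in $L^2$.

We claim that if $F$ lies in the domain of $\widetilde H$ and
$G=(\widetilde H-E)F\in\CS$, then $F\in\CS$. For $n\geq1$ and $R\geq1$, put
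$\rho=\min\bigl((1+w^2+\xi^2)^{1/2},R\bigr)^n$. Then
$|\nabla\rho|\leq n\rho$. The quadratic form of $\widetilde H$ at $\rho F$
equals
\[
E\|\rho F\|_2^2+\operatorname{Re}\langle\rho G,\rho F\rangle
+\|F\nabla\rho\|_2^2 .
\]
By (\ref{eq:form}), it follows that
\[
\int P|\rho F|^2\leq(E+n^2+1)\|\rho F\|_2^2+\|\rho G\|_2^2 .
\]
Outside a ball depending only on $n$ we have $P\geq E+n^2+2$. So
$\|\rho F\|_2$ is bounded independently of $R$. Thus every polynomial
multiple of $F$ lies in $L^2$. Now apply interior elliptic estimates on unit
balls to $\Delta F=(w^{2k}\xi^2-E)F-G$. By induction, the same holds for
every derivative of $F$. This proves the claim.

In particular $\phi\in\CS$. Since $\phi$ is real and $D$ is real and
skew-symmetric, $D\phi$ is orthogonal to $\phi$. The eigenvalue $E$ is
simple and isolated, so $(\widetilde H-E)\phi_1=D\phi$ has a solution. By
the claim, $\phi_1\in\CS$. The inverse Fourier transform gives the
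lemma.\hfill$\Box$

\end{document}
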